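\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem*{thmstar}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\An}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\Mmax}{\mathcal M_{\max}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
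\newcommand{\lu}{\mathsf u}
\newcommand{\lv}{\mathsf v}
\newcommand{\lgg}{\mathsf g}
\numberwithin{equation}{section}

\begin{document}

\title[Almost sure failure of TPO]{Almost sure failure of typical periodic optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an open set of smooth chaotic maps of the $3$-torus in which almost every map fails to have typical periodic optimization (TPO). All of these maps are topologically exact, have dense repelling periodic points, and have a positive Lyapunov exponent along every orbit. Yet in an open set of one-parameter families, Lebesgue almost every member has infinitely many non-periodic invariant measures, each of which is the unique maximizing measure throughout an open set of $C^r$ functions, for every $r>1$. So the conjecture, originating with Hunt \& Ott, that typical chaotic systems have TPO is false. The same failure occurs for mixing attractors of invertible systems.

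The measures are carried by normally hyperbolic circles with Diophantine dynamics. Any one such circle can be spoiled by mode locking. The main ingredient is a renormalization which, near every parameter and at arbitrarily small scales, produces a new circle that is Diophantine for a definite proportion of the nearby parameters.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Which invariant measure of a chaotic system gives the largest average to a given smooth function? On the strength of numerical experiments, Hunt \& Ott \cite{HO96,HO96b} proposed that, for a typical chaotic system and a typical function, the answer is a periodic orbit measure. This property of the system is called \emph{typical periodic optimization (TPO)}; see \cite{Boc18,Jen19} for surveys, and the introductions of \cite{DLZ,GSZ} for recent statements of the conjecture.

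For uniformly hyperbolic systems, Yuan \& Hunt \cite{YH99} conjectured that TPO holds without exception. This is known for Lipschitz, H\"older and $C^1$ functions, by work of Contreras \cite{Con16} and of Huang, Lian, Ma, Xu \& Zhang \cite{HLMXZ}. Following \cite{BZ16,DLZ}, the version in which typical functions are the prevalent ones was proved by Hao, Koval \& Li \cite{HKL} for Lipschitz functions on shifts of finite type. Gao, Shen \& Zhang \cite{GSZ} proved both versions for smooth functions over analytic expanding circle maps.

Away from uniform hyperbolicity TPO can fail, and the question is how often. Hao, Huang, Jenkinson \& Li showed that almost every beta-transformation has TPO \cite{HHJL}, and established TPO for generic members of other classes of maps \cite{HHJL2}. Huang, Jenkinson, Xu \& Zhang \cite{HJXZ} then found beta-shifts and beta-transformations with a non-periodic measure that is maximizing for an open set of functions. The parameters without TPO are dense, but they form a set of packing dimension zero. In that family, therefore, the counterexamples are negligible, and the conjecture of Hunt \& Ott survives.

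We show that in general they are not negligible (see Section \ref{sec:statement} for precise statements).

\begin{thmstar}
There is a non-empty open set of smooth one-parameter families of chaotic maps of $\T^3$ such that, in each of these families, Lebesgue almost every map fails to have TPO in every space $C^r(\T^3)$, $1<r\le\infty$. Almost every map has infinitely many non-periodic invariant measures, each of which is the unique maximizing measure for a non-empty open set of functions.
\end{thmstar}

Our starting point is the mechanism of \cite{HJXZ}: a measure can be made stably maximizing if functions on its support are cohomologically rigid. There the support is a Sturmian subshift. Here it is a normally hyperbolic circle on which the dynamics is a Diophantine rotation. By the classical theory of circle maps \cite{Arn61,Her77}, one such circle already gives failure of TPO for a set of parameters of positive measure. It cannot be expected to give more, since its rotation number is usually rational on a dense open set of parameters.

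The substance of the theorem is the passage from positive probability to probability one. This needs infinitely many circles, of unbounded period, whose return maps stay uniformly close to rotations, and it needs them for \emph{every} map in an open set. We obtain them from orbits which contract a two-dimensional centre direction for a long time, and then expand it for equally long. The itinerary is chosen so that the two phases cancel. The choice is a form of the blender argument of Bonatti \& D\'iaz \cite{BD96}.

The closest earlier work we know concerns other questions. Blenders were used to control jets of return maps by Asaoka, Shinohara \& Turaev \cite{AST17}, and to control their dependence on parameters by Berger \cite{Ber16}. Berger \cite{Ber21} and Barrientos \& Raibekas \cite{BR} produced normally hyperbolic circles in locally generic families. Those constructions perturb the family to create the circles. Ours leaves the family unchanged, and applies the Lebesgue density theorem instead.

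Our maps are not uniformly hyperbolic, and the Yuan--Hunt conjecture for smooth functions is not settled here. The method says nothing about Lipschitz functions. The measures we find have zero entropy, so they are consistent with the weaker expectation \cite{Boc18} that typical maximizing measures have low complexity.

\section{Statement of results}\label{sec:statement}

\subsection{Notation, and typical periodic optimization}

Let $T$ be a continuous self-map of a compact manifold $M$, possibly with boundary. A $T$-invariant Borel probability measure is \emph{maximizing} for $f\in C(M)$ if no other such measure gives $f$ a larger integral. The set of maximizing measures is written $\Mmax(T,f)$. For non-integer $r$, the symbol $C^r(M)$ denotes the usual H\"older space.

\begin{defn}
The map $T$ has \emph{TPO in $C^r(M)$} if the functions $f$ for which $\Mmax(T,f)$ consists of a single periodic orbit measure are dense in $C^r(M)$. An invariant measure $\mu$ is \emph{stably maximizing in $C^r(M)$} if $\Mmax(T,f)=\{\mu\}$ for all $f$ in some non-empty open subset of $C^r(M)$.
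\end{defn}

A non-periodic stably maximizing measure rules out TPO. It also rules out the variant with ``prevalent'' in place of ``dense'', because prevalent sets are dense \cite{HSY}.

The word ``chaotic'' has no agreed definition, so we adopt a strong one.

\begin{defn}\label{def:chaotic}
A $C^1$ map $T:M\to M$ is \emph{chaotic} if:
\begin{enumerate}
\item[(i)] it is topologically exact, i.e.\ every non-empty open set is mapped onto $M$ by some iterate;
\item[(ii)] its repelling periodic points are dense;
\item[(iii)] $\liminf_{n\to\infty}\frac1n\log\|DT^n(q)\|>0$ for all $q\in M$.
\end{enumerate}
\end{defn}

\subsection{Results for maps of the torus}

Maps of $\T^3$ can be translated by functions $\T^3\to\R^3$, and we measure the distance between nearby maps by the norm of their difference. A family $(T_a)$ is $C^k$ if $(a,q)\mapsto T_a(q)$ is $C^k$. Our main result is the following.

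\begin{thmx}[\textbf{Almost sure failure of TPO}]\label{thm:A}
There exist an integer $k\ge2$, a $C^\infty$ covering map $T_*:\T^3\to\T^3$, a $C^\infty$ function $V:\T^3\to\R^3$, and $\delta>0$, with the following properties.
\begin{enumerate}
\item[(i)] Every map in $\cU:=\{T:\|T-T_*\|_{C^k}<\delta\}$ is chaotic.
\item[(ii)] Let $P$ be a bounded open interval, and let $(T_a)_{a\in P}$ be a $C^k$ family of maps in $\cU$ with
\begin{equation}\label{eq:transverse}
\|\partial_aT_a-V\|_{C^{k-1}(P\times\T^3)}<\delta .
\end{equation}
Then for Lebesgue almost every $a\in P$, the map $T_a$ has infinitely many non-periodic invariant measures that are stably maximizing in $C^r(\T^3)$ for all $r\in(1,\infty]$.
\end{enumerate}
\end{thmx}

There are two customary meanings of ``almost every map'': one through typical families, and one through the probes of Hunt, Sauer \& Yorke \cite{HSY}. Theorem \ref{thm:A} gives failure of TPO in both senses.

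\begin{corx}[\textbf{Typical chaotic systems need not have TPO}]\label{cor:B}
\leavevmode
\begin{enumerate}
\item[(i)] There is a non-empty open set of $C^\infty$ families $(T_b)_{b\in[-1,1]}$ of chaotic maps of $\T^3$ such that, in each family, for almost every $b$ the map $T_b$ does not have TPO in any $C^r(\T^3)$, $1<r\le\infty$.
\item[(ii)] For every $T\in\cU$, the set of $a\in\R$ such that $T+aV$ lies in $\cU$ and has TPO in some $C^r(\T^3)$, $1<r\le\infty$, has Lebesgue measure zero.
\end{enumerate}
\end{corx}

Non-invertibility is not essential.

\begin{corx}[\textbf{Invertible systems}]\label{cor:C}
Let $N$ be the product of $\T^3$ with a closed $6$-ball. There is a non-empty open set of $C^\infty$ families $(\widehat T_b)_{b\in[-1,1]}$ of embeddings of $N$ into its interior with the following properties. For all $b$, the attractor $\bigcap_n\widehat T_b^{\,n}(N)$ is topologically mixing and has dense periodic points. For almost every $b$, the map $\widehat T_b$ does not have TPO in any $C^r(N)$, $1<r\le\infty$.
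\end{corx}

\subsection{Quasi-periodic cycles}

Write $\T=\R/\Z$, and $\|\omega\|_\T$ for the distance from $\omega$ to $\Z$. A number $\omega$ is of \emph{Roth type} if $\inf_{j\ge1}j^\tau\|j\omega\|_\T>0$ for all $\tau>1$. Almost every number is of Roth type.

\begin{defn}\label{def:cycle}
Let $T:M\to M$ be $C^2$. A \emph{quasi-periodic cycle of period $p$} is a disjoint union $\Omega=\Gamma\cup T\Gamma\cup\dots\cup T^{p-1}\Gamma$ such that:
\begin{enumerate}
\item[(Q1)] $\Gamma$ is the image of a $C^2$ embedding $h:\T\to M$ satisfying $T^p(h(\theta))=h(\theta+\omega)$, with $\omega$ of Roth type;
\item[(Q2)] there are a neighbourhood $W$ of $\Gamma$ and constants $C>0$, $\vartheta\in(0,1)$ such that, whenever $q,T^pq,\dots,T^{np}q\in W$,
\[
d(T^{jp}q,\Gamma)\le C(\vartheta^j+\vartheta^{n-j})\qquad(0\le j\le n).
\]
\end{enumerate}
\end{defn}

Condition (Q2) is the only consequence of normal hyperbolicity that we need. A quasi-periodic cycle carries exactly one invariant probability measure $\mu_\Omega$, and this measure has no atoms. Theorem \ref{thm:A}(ii) follows from the next two results.

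\begin{thmx}[\textbf{Stability of quasi-periodic maximizing measures}]\label{thm:D}
If $\Omega$ is a quasi-periodic cycle of a $C^2$ map $T:M\to M$, then $\mu_\Omega$ is stably maximizing in $C^r(M)$ for all $r\in(1,\infty]$.
\end{thmx}

\begin{thmx}[\textbf{Abundance of quasi-periodic cycles}]\label{thm:E}
In every family as in Theorem \ref{thm:A}(ii), almost every map has quasi-periodic cycles of arbitrarily large period.
\end{thmx}

\subsection{The proof strategy}

On a quasi-periodic cycle, every $C^r$ function with $r>1$ is cohomologous to a constant, with a H\"older transfer function. By (Q2), an orbit segment near the cycle therefore gains only a bounded amount from a perturbation of the function. A penalty for leaving a neighbourhood of the cycle outweighs this gain, and Theorem \ref{thm:D} follows.

The map $T_*$ is a skew product $(x,y)\mapsto(mx,\phi_x(y))$, with $x\in\T$ and $y$ in a $2$-torus. Over finitely many intervals of the base, which we call letters, the fibre map is prescribed. One letter acts by the expansion $Q=\operatorname{diag}(3,2)$. A finite set $\cS$ of letters acts by affine contractions close to $Q^{-1}$. One letter is a translation by the parameter. A last letter acts by an annulus map $G$ with an attracting Diophantine circle.

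Suppose a word acts on the fibre by a map $H$ close to the identity. Adding a contracting letter $s$ at its beginning and the expanding letter at its end replaces $H$ by $Q\circ H\circ s$. This operation shrinks the non-linear part of $H$, and the affine part can be corrected by the choice of $s$. Meanwhile the effect of the parameter grows by a factor close to $3$.

So at any parameter there are arbitrarily long words which, after rescaling the parameter, act almost exactly as a family of translations. Following such a word by $G$ gives a return map uniformly close to one fixed model family. A definite proportion of the rescaled parameters then have a quasi-periodic cycle. Hence the parameters without such cycles have no density point, which gives Theorem \ref{thm:E}.

The maps in $\cU$ are not skew products. We handle this by writing all return maps in Shilnikov's cross form (see \cite{SSTC}).

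\subsection{Organisation of the paper}

Section \ref{sec:prelim} collects the tools we use, and Section \ref{sec:stability} proves Theorem \ref{thm:D}. Section \ref{sec:model} studies the model family. Section \ref{sec:maps} defines $T_*$ and proves Theorem \ref{thm:A}(i). Section \ref{sec:renorm} carries out the renormalization. Section \ref{sec:proofs} proves Theorem \ref{thm:E} and the remaining results.

\section{Preliminaries}\label{sec:prelim}

In this section we record an implicit function estimate and two classical facts about rotations.

\subsection{Further notation}

We give $\R^n$ the maximum norm. For a map $\phi$, the quantity $\|D^i\phi\|$ is the supremum, over the domain of $\phi$, of the operator norm of the $i$th derivative, and $\|\phi\|_{C^k}:=\max_{0\le i\le k}\|D^i\phi\|$. Birkhoff sums are written $S_jg:=\sum_{i<j}g\circ T^i$, and $R_\omega$ is the rotation $\theta\mapsto\theta+\omega$ of $\T$.

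\begin{lem}\label{lem:ift}
Let $z_0$ be a $C^k$ map from a compact domain $\mathcal X\subset\R^i$ to $\R^j$, with $\|z_0\|_{C^k}\le K$. Let $E$ be a $C^k$ map from $\{(z,\zeta):\zeta\in\mathcal X,\ |z-z_0(\zeta)|\le c\}$ to $\R^j$. There is $C=C(i,j,k,K,c)$ such that, if $\|E\|_{C^k}\le1/C$, then the equation
\[
z=z_0(\zeta)+E(z,\zeta)
\]
has a unique solution $z(\zeta)$. It is $C^k$, and $\|z-z_0\|_{C^k}\le C\|E\|_{C^k}$.
\end{lem}

\begin{proof}
The contraction principle and the implicit function theorem give a unique $C^k$ solution. Differentiating $l$ times expresses $(\id-\partial_zE)D^l(z-z_0)$ as a sum of terms, each a derivative of $E$ applied to derivatives of $z_0$ of order at most $l$ and derivatives of $z$ of order less than $l$. The estimate follows by induction on $l$.
\end{proof}

\subsection{Small divisors}

The following estimate is standard; the argument is R\"ussmann's \cite{Rus75}.

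\begin{lem}\label{lem:divisors}
Let $\omega$ be of Roth type and let $1<r<2$. There are $\alpha\in(0,1)$ and $C>0$ such that every $g\in C^r(\T)$ with zero mean equals $u\circ R_\omega-u$ for some $u$ with $\|u\|_{C^\alpha}\le C\|g\|_{C^r}$.
\end{lem}

\begin{proof}
Choose $1<\tau<r$ and $0<\alpha<r-\tau$. Put $\hat u_0:=0$ and $\hat u_j:=\hat g_j/(e^{2\pi ij\omega}-1)$ for $j\neq0$. For $J\ge1$, the points $j\omega$ with $|j|<2J$ are separated in $\T$ by a constant multiple of $J^{-\tau}$. Hence $\sum_{0<|j|<2J}\|j\omega\|_\T^{-2}\le CJ^{2\tau}$. Also $\sum_{|j|\ge J}|\hat g_j|^2\le CJ^{-2r}\|g\|_{C^r}^2$. By the Cauchy--Schwarz inequality,
\[
\sum_{J\le|j|<2J}|\hat u_j|\le CJ^{\tau-r}\|g\|_{C^r}.
\]
Summing over powers of two gives $\sum_j|j|^\alpha|\hat u_j|\le C\|g\|_{C^r}$, which implies the lemma.
\end{proof}

\subsection{Linearization of circle maps}

Fix a constant $c_*>0$ so small that the set
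\[
\cD:=\{\omega\in(0,1):\omega\text{ is of Roth type, and }\|j\omega\|_\T\ge c_*j^{-2}\text{ for all }j\ge1\}
\]
has positive measure. Fix a density point $\omega_0\in\cD$ of $\cD$. We use the local conjugacy theorem of Arnold and Moser in the following form (see \cite{Mos66} and \cite[Annexe]{Her79}).

\begin{thm}\label{thm:kam}
There are an integer $k_0\ge2$ and $\eps_1>0$ with the following property. If $R$ is a $C^{k_0}$ diffeomorphism of $\T$ with rotation number $\omega\in\cD$, and $\|R-R_\omega\|_{C^{k_0}}<\eps_1$, then $R=h\circ R_\omega\circ h^{-1}$ for a $C^2$ diffeomorphism $h$ with $\|h-\id\|_{C^2}\le1/2$.
\end{thm}

From now on $k:=k_0+2$.

\section{Stability of quasi-periodic maximizing measures}\label{sec:stability}

In this section we prove Theorem \ref{thm:D}. The extension of the transfer function, and the absorption of the remainder by a penalty, are modelled on the stability argument of \cite{HJXZ}.

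\begin{lem}\label{lem:near}
A quasi-periodic cycle $\Omega$ has an open neighbourhood $U$ such that for each $\alpha>0$ there is $C>0$ with
\[
\int d(\cdot,\Omega)^\alpha\,d\nu\le C\,\nu(M\setminus U)
\]
for all $T$-invariant probability measures $\nu$.
\end{lem}

\begin{proof}
Choose disjoint open neighbourhoods $U_j$ of the circles $T^j\Gamma$, $j\in\Z/p\Z$, such that $U_0\subseteq W$ and $T(U_j)$ meets no $U_i$ with $i\ne j+1$. Let $U$ be their union. An orbit segment $q,\dots,T^nq$ in $U$ visits $U_0$ once in every $p$ steps. Since $T$ is Lipschitz, (Q2) gives
\[
d(T^jq,\Omega)\le C\bigl(\vartheta^{j/p}+\vartheta^{(n-j)/p}\bigr)\qquad(0\le j\le n).
\]
So the sum of $d(\cdot,\Omega)^\alpha$ along any orbit segment in $U$ is bounded by a constant. Cutting an arbitrary orbit at its visits to $M\setminus U$, we obtain
\[
\sum_{j<n}d(T^jq,\Omega)^\alpha\le C\bigl(1+\#\{j<n:T^jq\notin U\}\bigr).
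\]
Integrate with respect to $\nu$, divide by $n$, and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $U$ be as in Lemma \ref{lem:near}. Choose $f_0\in C^\infty(M)$ with $f_0\le0$, with $f_0=0$ on $\Omega$, and with $f_0=-1$ outside $U$. We show that $\Mmax(T,f_0+g)=\{\mu_\Omega\}$ whenever $\|g\|_{C^r}$ is small. It suffices to do this for $1<r<2$.

Put $c:=\int g\,d\mu_\Omega$. The function $S_p(g-c)\circ h$ on $\T$ has zero mean, and its $C^r$ norm is at most $C\|g\|_{C^r}$. By Lemma \ref{lem:divisors} there is a function $u$ on $\Gamma$, with $\|u\|_{C^\alpha}\le C\|g\|_{C^r}$, such that $S_p(g-c)=u\circ T^p-u$ on $\Gamma$. Extend it to $\Omega$ by
\[
u(T^jq):=u(q)+S_j(g-c)(q)\qquad(q\in\Gamma,\ 0<j<p).
\]
Each $T^j\circ h$ is an embedding, since $T^p\circ h$ is. So $u$ is $\alpha$-H\"older on $\Omega$, with norm at most $C\|g\|_{C^r}$, and $g-c=u\circ T-u$ on $\Omega$. By McShane's theorem \cite{McS34} we may extend $u$ to $M$ with the same H\"older seminorm.

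The function $g-c-u\circ T+u$ vanishes on $\Omega$, and its $\alpha$-H\"older seminorm is at most $C\|g\|_{C^r}$. It is therefore bounded by $C\|g\|_{C^r}\,d(\cdot,\Omega)^\alpha$. By Lemma \ref{lem:near}, every invariant probability measure $\nu$ satisfies
\[
\int(f_0+g)\,d\nu\le c-\bigl(1-C\|g\|_{C^r}\bigr)\,\nu(M\setminus U),
\]
whereas $\int(f_0+g)\,d\mu_\Omega=c$. If $C\|g\|_{C^r}<1$, then every maximizing measure $\nu$ has $\nu(M\setminus U)=0$. Lemma \ref{lem:near} shows that $\nu$ is then supported by $\Omega$, so $\nu=\mu_\Omega$.
\end{proof}

\begin{rem}
When $M=\T^3$, the open sets just found contain trigonometric polynomials. So TPO also fails in every space of analytic functions that contains the trigonometric polynomials and embeds continuously in $C^2(\T^3)$.
\end{rem}

\section{A model family on the annulus}\label{sec:model}

In this section we define the model family, and show that all nearby families have Diophantine circles for a definite proportion of their parameters.

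Write points of $\R^2$ as $y=(1+\varrho)(\cos2\pi\theta,\sin2\pi\theta)$, and set
\[
\An:=\{|\varrho|\le1/4\},\qquad\An^+:=\{|\varrho|\le1/2\},\qquad e:=(1,0).
\]
The functions $\varrho$ and $\Theta:=\theta+\frac{\varrho}{2\pi}\cos2\pi\theta\in\T$ are smooth coordinates on $\An^+$. In these coordinates define
\[
G(\varrho,\Theta):=(\varrho/2,\ \Theta+\omega_0).
\]
For $|t|\le1/10$ let $G_t(y):=G(y+te)$. This maps $\An$ into $\{|\varrho|\le7/40\}$.

The circle $\{\varrho=0\}$ is normally hyperbolic for $G$ to all orders. By the persistence theorem \cite{Fen71}, \cite[Thm.~4.1]{HPS}, every $g:\An\to\An$ that is sufficiently $C^{k-1}$-close to $G$ restricts to a diffeomorphism of a circle $\{\varrho=\gamma_g(\Theta)\}$. Moreover $\|\gamma_g\|_{C^{k_0}}\to0$ as $g\to G$. Let $R[g]$ denote this circle diffeomorphism in the coordinate $\Theta$, and put $v_g:=\varrho-\gamma_g(\Theta)$. If $g$ is close enough to $G$, then
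\begin{equation}\label{eq:normal}
|v_g(g(y))|\le\tfrac34|v_g(y)|\qquad(y\in\An),
\end{equation}
because $v_g\circ g$ vanishes where $v_g$ does, and its $\varrho$-derivative is close to $1/2$.

Let $g'$ be another such map. By \eqref{eq:normal}, $|v_g(g'(y))|\le\frac34|v_g(y)|+C\|g-g'\|_{C^0}$. Taking the supremum over the invariant circle of $g'$ gives $\|\gamma_g-\gamma_{g'}\|_{C^0}\le4C\|g-g'\|_{C^0}$. Consequently
\begin{equation}\label{eq:lipschitz}
\|R[g]-R[g']\|_{C^0}\le C\|g-g'\|_{C^0}.
\end{equation}

\begin{prop}\label{prop:model}
There are $t_0\in(0,1/10)$, $\eps_0>0$ and $c_0>0$ with the following property. Let $(g_t)_{|t|\le t_0}$ be a family of self-maps of $\An$ which is $\eps_0$-close to $(G_t)$ in $C^{k-1}(\An\times[-t_0,t_0])$. Then every $g_t$ satisfies \eqref{eq:normal}. Moreover there is a Borel set of parameters $t$, of measure at least $c_0$, for which $R[g_t]$ is $C^2$-conjugate to a rotation by a number in $\cD$.
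\end{prop}

\begin{proof}
We first show that the rotation number varies in the model. We have
\[
\Theta(G_t(y))=\Theta(y)+\omega_0+t\,\partial_{y_1}\Theta(y)+O(t^2).
\]
Integrate this against an invariant probability measure on the invariant circle of $G_t$. As $t\to0$, these measures converge to Lebesgue measure on $\{\varrho=0\}$, since $\omega_0$ is irrational. On that circle $\partial_{y_1}\Theta=(\cos^22\pi\theta-\sin2\pi\theta)/2\pi$, which has mean $1/4\pi$. So
\[
\rot R[G_t]=\omega_0+t/4\pi+o(t).
\]

We can therefore choose $t_0$, and then $\beta>0$ and $\eps_0$, so that the following holds for every family $(g_t)$ as in the statement. The maps $g_t$ satisfy \eqref{eq:normal} and \eqref{eq:lipschitz}. The continuous function $\omega(t):=\rot R[g_t]$ satisfies
\[
\|R[g_t]-R_{\omega(t)}\|_{C^{k_0}}<\eps_1,\qquad \omega(-t_0)<\omega_0-\beta,\qquad\omega(t_0)>\omega_0+\beta .
\]

We now use an argument of Herman \cite{Her77}. Let $E:=\{t:\omega(t)\in\cD\}$. For $t\in E$, Theorem \ref{thm:kam} gives a conjugacy $h$ from $R_{\omega(t)}$ to $R[g_t]$, and $h^{-1}$ is $2$-Lipschitz. For any $t'$, the map $h^{-1}\circ R[g_{t'}]\circ h$ is thus within $2\|R[g_{t'}]-R[g_t]\|_{C^0}$ of $R_{\omega(t)}$. By \eqref{eq:lipschitz},
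\[
|\omega(t')-\omega(t)|\le C|t'-t|,
\]
with $C$ independent of the family. So $\omega$ is $C$-Lipschitz on $E$. By the intermediate value theorem, $\omega(E)$ contains $\cD\cap(\omega_0-\beta,\omega_0+\beta)$. Hence
\[
\Leb(E)\ge C^{-1}\Leb\bigl(\cD\cap(\omega_0-\beta,\omega_0+\beta)\bigr)=:c_0,
\]
which is positive by the choice of $\omega_0$.
\end{proof}

\section{An open set of chaotic maps}\label{sec:maps}

In this section we define $T_*$ and $V$, and prove Theorem \ref{thm:A}(i).

Three constants remain to be chosen, in the following order. First comes a small $\eps\in(0,1/100)$, depending only on $k$, $G$ and Proposition \ref{prop:model}. Next comes a large integer $m\ge1/\eps$. Last comes a small $\delta>0$. Each will be subject to finitely many conditions.

\subsection{The letters}

Let $Q:=\operatorname{diag}(3,2)$. The distance between affine maps $A,A'$ of $\R^2$ is $\max\{|A(0)-A'(0)|,\|DA-DA'\|\}$. Let $\cA$ be the compact set of affine maps at distance at most $\eps$ from the identity. By compactness there is a finite set $\cS\subseteq\{(QA)^{-1}:A\in\cA\}$ such that
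\begin{equation}\label{eq:net}
\text{for each }A\in\cA\text{ there is }s\in\cS\text{ with }\operatorname{dist}(QAs,\id)<\eps/2 .
\end{equation}
Every $s\in\cS$ preserves orientation, and satisfies
\begin{equation}\label{eq:s}
\|Ds\|\le0.51,\qquad s([-2,2]^2)\subseteq[-1.1,1.1]^2 .
\end{equation}

The \emph{letters} are the elements of $\cS$, together with three further symbols $\lu,\lv,\lgg$. To each letter $\ell$ we attach a planar map $\phi_\ell$:
\[
\phi_s:=s\quad(s\in\cS),\qquad\phi_\lu:=Q,\qquad\phi_\lv:=\id,\qquad\phi_\lgg:=G .
\]
Its domain is $Y_\ell:=[-10,10]^2$ if $\ell\ne\lgg$, and $Y_\lgg:=\An^+$.

\subsection{The map \texorpdfstring{$T_*$}{T*}}

Each embedding $Q^{-1}\phi_\ell:Y_\ell\to\R^2$ is isotopic to the inclusion. By the isotopy extension theorem there is a compactly supported smooth isotopy $(\Psi^\ell_\tau)_{0\le\tau\le1}$ of $\R^2$, with $\Psi^\ell_0=\id$ and $Q\Psi^\ell_1=\phi_\ell$ on $Y_\ell$. Choose $\Lambda$ so that the supports of these isotopies, and the sets $Y_\ell$, lie in $(-\Lambda/2,\Lambda/2)^2$. After a linear change of coordinates we may take
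\[
\T^3=\T\times(\R^2/\Lambda\Z^2),
\]
and regard the $\Psi^\ell_\tau$ as diffeomorphisms of the second factor.

Give the letters distinct indices $j_\ell\in\{10,20,30,\dots\}$, and let
\[
X_\ell:=\bigl[(j_\ell-2)/m,\ (j_\ell+3)/m\bigr].
\]
For large $m$ there are smooth functions $\chi_\ell:\T\to[0,1]$, with pairwise disjoint supports in $(0,1/8)$, such that $\chi_\ell=1$ on $X_\ell$. Put $\Psi_x:=\Psi^\ell_{\chi_\ell(x)}$ if $x$ is in the support of $\chi_\ell$, and $\Psi_x:=\id$ for all other $x$. Define
\[
T_*(x,y):=\bigl(mx,\ Q\Psi_x(y)\bigr),\qquad V(x,y):=\bigl(0,\ \chi_\lv(x)e\bigr).
\]
Then $T_*$ is a smooth covering map. It equals $(mx,\phi_\ell(y))$ on $X_\ell\times Y_\ell$. It equals the linear expanding map $L:=\operatorname{diag}(m,3,2)$ whenever $x\notin(0,1/8)$.

\subsection{Proof of Theorem \ref{thm:A}(i)}

The argument is of the kind used for robustly transitive endomorphisms by Lizana \& Pujals \cite{LP13}.

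\begin{proof}
The norms $\|D_y(Q\Psi_x)\|$ are bounded independently of $m$. So if $m$ is large, then for some $K_0$ the cone field $\{|v_y|\le K_0|v_x|\}$ is mapped strictly into itself by $DT_*$. For small $\delta$, every $T\in\cU$ is a covering map which preserves this cone field and multiplies $|v_x|$ by at least $m/2$ within it. This gives Definition \ref{def:chaotic}(iii).

Let $\cR:=\{1/4\le x\le3/4\}$. On the $1/8$-neighbourhood of $\cR$ we have $T_*=L$, so there $\|DT^{-1}\|\le2/3$. Hence for $q\in\cR$, the inverse branch of $T$ sending $Tq$ to $q$ is a $\frac23$-contraction from $B(Tq,1/8)$ into $B(q,1/8)$.

We claim that there is $n_0$ such that
\begin{equation}\label{eq:onto}
T^{n_0}\bigl(B(q,1/16)\bigr)=\T^3\qquad(q\in\cR,\ T\in\cU).
\end{equation}
Write $B(q,1/32)=X\times Y$, and choose $n_0$ with $2^{n_0}>16\Lambda$. As $m\ge32$, there is an interval $X'\subseteq X$ such that $m^iX'\subseteq[1/4,3/4]$ in $\T$ for $0<i<n_0$, and $m^{n_0}X'=\T$. On $X'\times Y$ we have $T_*^{n_0}=L^{n_0}$, and $L^{n_0}(X'\times Y)=\T^3$. If $\delta$ is small, every preimage of a point under $T_*^{n_0}$ is within $1/32$ of a preimage under $T^{n_0}$. This proves \eqref{eq:onto}.

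Now let $O$ be a non-empty open set. It contains a horizontal arc, and some iterate of this arc is a curve in the cone field of horizontal length at least $2$. Any such curve has a subarc in $\cR$ whose image is again such a curve. By nested intervals, some $q\in O$ has $T^nq\in\cR$ for all large $n$.

For large $n$, let $\varphi_n$ be the inverse branch of $T^n$ on $B(T^nq,1/8)$ that sends $T^nq$ to $q$. Its Lipschitz constant tends to zero, so its image lies in $O$ when $n$ is large. Then $T^{n+n_0}(O)=\T^3$ by \eqref{eq:onto}, so $T$ is exact.

Finally, \eqref{eq:onto} gives an inverse branch $\varphi'$ of $T^{n_0}$ with $\varphi'(q)\in B(T^nq,1/16)$. There is a closed ball $B\subseteq O$ about $q$, independent of $n$, with $\varphi'(B)\subseteq B(T^nq,1/8)$. For large $n$, the map $\varphi_n\circ\varphi'$ is a contraction of $B$ into itself. Its fixed point is a repelling periodic point of $T$ in $O$.
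\end{proof}

\section{Renormalization}\label{sec:renorm}

In this section we show that, near every parameter, a family as in Theorem \ref{thm:A}(ii) has return maps of arbitrarily large period that are close to the model family.

Fix such a family, and a parameter $a_0\in P$. Translate the parameter so that $a_0=0$. By \eqref{eq:transverse} there is a compact interval $P'\subseteq P$, with $0$ in its interior, on which
\begin{equation}\label{eq:family}
T_a=T_*+aV+O(\delta).
\end{equation}
Here and below, $O(\delta)$ denotes a term whose $C^k$ norm in all the variables is at most $C\delta$. The constant $C$ may depend on $T_*$, but not on the family, on $a_0$, or on the lengths of the words considered. The notation $O(\eps)$ is used in the same way, with $C$ depending only on $k$ and $G$. Since $\delta$ is chosen last, an $O(\delta)$ term is also $O(\eps)$.

\subsection{Cross forms}

Let $I:=[-1,2]$. For a \emph{scale} $\sigma\in(0,1]$ we write $a=\sigma t$, and let $P_\sigma:=\{t\in[-1,1]:\sigma t\in P'\}$.

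\begin{defn}
A \emph{cross form}, at scale $\sigma$, for a word $\ell_1\cdots\ell_p$ is a pair of $C^k$ functions $\xi(x',y,t)\in X_{\ell_1}$ and $\eta(x',y,t)\in\R^2$, defined for $x'\in I$ and for $(y,t)$ in a specified domain, such that
\[
T_{\sigma t}^p\bigl(\xi(x',y,t),y\bigr)=\bigl(x',\eta(x',y,t)\bigr)\quad\text{in }\T^3,
\]
and such that, for $0\le i<p$, the $i$th iterate of $(\xi(x',y,t),y)$ has first coordinate in $X_{\ell_{i+1}}$.
\end{defn}

So a cross form gives the initial value of $x$ and the final value of $y$ in terms of the final value of $x$ and the initial value of $y$. By \eqref{eq:family} and Lemma \ref{lem:ift}, each letter $\ell\ne\lv$ has a cross form at every scale, on $I\times Y_\ell\times P_\sigma$, with
\begin{equation}\label{eq:letters}
\xi_\ell=(j_\ell+x')/m+O(\delta),\qquad\eta_\ell=\phi_\ell(y)+O(\delta).
\end{equation}
At scale $1$, the letter $\lv$ has a cross form with
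\begin{equation}\label{eq:letterv}
\xi_\lv=(j_\lv+x')/m+O(\delta),\qquad\eta_\lv=y+te+O(\delta).
\end{equation}

\subsection{Long words close to the identity}

Let $K$ be a large constant, to be fixed below before $\delta$ is chosen. For $\eta=(\eta_1,\eta_2)$, let $A_\eta$ be the affine map $y\mapsto\eta(0)+\partial_y\eta(0)y$, where $0$ stands for $(x',y,t)=(0,0,0)$.

\begin{defn}\label{def:tame}
A cross form $(\xi,\eta)$ on $I\times[-2,2]^2\times P_\sigma$ is \emph{tame} if:
\begin{enumerate}
\item[(T1)] $\|D^i\xi\|\le2/m$ for $1\le i\le k$;
\item[(T2)] $\|\partial_{x'}\eta\|\le K\delta$, $\ \|\partial_t\eta_2\|\le K\delta$, and $\|D^i\eta\|\le K\delta$ for $2\le i\le k$;
\item[(T3)] $A_\eta\in\cA$ and $|\partial_t\eta_1(0)-1|\le\eps$.
\end{enumerate}
\end{defn}

We require $\delta$ to be so small that $K\delta\le\eps/100$. By Taylor's formula, a tame cross form then takes values $\eta\in[-4,4]^2$, and satisfies
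\begin{equation}\label{eq:nearid}
\eta=y+te+O(\eps).
\end{equation}
In particular its $C^k$ norm is bounded independently of $K$.

The next proposition is the main step.

\begin{prop}\label{prop:renorm}
For each $n\ge0$ there are a word $w_n$ of length $2n+1$, not containing $\lgg$, and a scale $\sigma_n\le2^{-n}$, such that $w_n$ has a tame cross form at scale $\sigma_n$.
\end{prop}

\begin{proof}
By \eqref{eq:letterv}, we may take $w_0:=\lv$ and $\sigma_0:=1$, if $K$ is large. Suppose that $w_n$ has a tame cross form $(\xi,\eta)$ at scale $\sigma_n$. By \eqref{eq:net}, choose $s\in\cS$ with $\operatorname{dist}(QA_\eta s,\id)<\eps/2$. Set
\[
w_{n+1}:=s\,w_n\,\lu,\qquad\kappa:=3\,\partial_t\eta_1(0)\in[2.97,3.03],\qquad\sigma_{n+1}:=\sigma_n/\kappa .
\]

\emph{Step 1: the new cross form.}
Let $(x',y,t)\in I\times[-2,2]^2\times P_{\sigma_{n+1}}$. At the old scale, the same parameter is $t/\kappa\in P_{\sigma_n}$. We seek the value $\bar y$ of the $y$-coordinate after the letter $s$, and the value $\bar x$ of the $x$-coordinate before the letter $\lu$. Writing $Z:=(\bar x,\bar y,t/\kappa)$, and taking the cross forms of the letters at scale $\sigma_{n+1}$, the equations for them are
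\[
\bar x=\xi_\lu\bigl(x',\eta(Z),t\bigr),\qquad\bar y=\eta_s\bigl(\xi(Z),y,t\bigr).
\]
By \eqref{eq:letters} and the uniform $C^k$ bounds on $\xi$ and $\eta$, the right-hand sides are $(j_\lu+x')/m+O(\delta)$ and $s(y)+O(\delta)$, as functions of all the variables including $\bar x$ and $\bar y$. By \eqref{eq:s}, the point $((j_\lu+x')/m,s(y))$ is at distance at least $1/2$ from the boundary of $I\times[-2,2]^2$. So Lemma \ref{lem:ift} gives a solution, with
\[
Z=Z_0+O(\delta),\qquad Z_0(x',y,t):=\bigl((j_\lu+x')/m,\ s(y),\ t/\kappa\bigr).
\]
The word $w_{n+1}$ therefore has the cross form
\begin{align}
\xi^+&:=\xi_s(\xi\circ Z,y,t)=(j_s+\xi\circ Z)/m+O(\delta),\label{eq:xiplus}\\
\eta^+&:=\eta_\lu(x',\eta\circ Z,t)=Q\,\eta\circ Z+O(\delta).\label{eq:etaplus}
\end{align}
The constants in these $O(\delta)$ terms do not depend on $K$ or on $n$.

\emph{Step 2: conditions \textup{(T1)} and \textup{(T2)}.}
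The map $Z_0$ is affine, and $\|DZ_0\|\le0.55$. By the chain rule, for $1\le i\le k$,
\[
D^i(\eta\circ Z)=(D^i\eta\circ Z)(DZ_0,\dots,DZ_0)
\]
up to an error of size at most $C\delta$. The same holds with $\xi$ in place of $\eta$. Hence there is a constant $C_1$, independent of $K$ and $n$, such that
\begin{align*}
\|D^i\xi^+\|&\le2/m^2+C_1\delta&&(1\le i\le k),\\
\|D^i\eta^+\|&\le3(0.55)^2K\delta+C_1\delta&&(2\le i\le k),\\
\|\partial_{x'}\eta^+\|&\le(3/m)K\delta+C_1\delta,\\
\|\partial_t\eta^+_2\|&\le(2/\kappa)K\delta+C_1\delta .
\end{align*}
The three factors multiplying $K\delta$ are all less than $0.91$. So (T2) holds for $\eta^+$ if $K\ge12C_1$, and we now fix such a $K$. Condition (T1) holds if $C_1\delta\le1/m$.

\emph{Step 3: condition \textup{(T3)}.}
By (T2), the quantities
\[
\eta(x',y,0)-A_\eta(y),\qquad\partial_y\eta-DA_\eta,\qquad\partial_t\eta_1-\partial_t\eta_1(0)
\]
are bounded by $CK\delta$ on the whole domain. By \eqref{eq:etaplus}, it follows that $A_{\eta^+}$ is within $C'K\delta$ of $QA_\eta s$. It also follows that $\partial_t\eta_1^+(0)$ is within $C'K\delta$ of $(3/\kappa)\partial_t\eta_1(0)=1$. Here $C'$ does not depend on $n$. If $C'K\delta\le\eps/2$, the choice of $s$ gives (T3).
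\end{proof}

\subsection{Invariant annuli}

Let $n$ be so large that $P_{\sigma_n}=[-1,1]$, and let $p:=2n+2$. We now add the letter $\lgg$ to the end of $w_n$.

Let $(\xi,\eta)$ be the tame cross form of $w_n$, and let $(x',y,t)\in I\times\An\times[-t_0,t_0]$. By \eqref{eq:nearid}, the points $\eta(\bar x,y,t)$, $\bar x\in I$, lie in $\An^+$ if $\eps$ is small. As in Step 1 above, the equation $\bar x=\xi_\lgg(x',\eta(\bar x,y,t),t)$ has a solution $\bar x=(j_\lgg+x')/m+O(\delta)$. So $w_n\lgg$ has the cross form
\[
\tilde\xi:=\xi(\bar x,y,t),\qquad\tilde\eta:=\eta_\lgg\bigl(x',\eta(\bar x,y,t),t\bigr)
\]
on $I\times\An\times[-t_0,t_0]$. By (T1), \eqref{eq:letters} and \eqref{eq:nearid}, and since $m\ge1/\eps$,
\begin{equation}\label{eq:final}
\|D^i\tilde\xi\|\le C\eps\quad(1\le i\le k),\qquad\tilde\eta=G_t(y)+O(\eps),
\end{equation}
where $C$ depends only on $k$.

\begin{prop}\label{prop:annulus}
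There are $C^{k-1}$ families $\psi_t:\An\to(0,1/8)$ and $g_t:\An\to\An$, for $|t|\le t_0$, such that $\|D\psi\|\le1$ and
\begin{equation}\label{eq:invariance}
\psi_t(y)=\tilde\xi\bigl(\psi_t(g_t(y)),y,t\bigr),\qquad g_t(y)=\tilde\eta\bigl(\psi_t(g_t(y)),y,t\bigr).
\end{equation}
The family $(g_t)$ is $\eps_0$-close to $(G_t)$ in $C^{k-1}(\An\times[-t_0,t_0])$.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of $C^k$ functions $\psi:\An\times[-t_0,t_0]\to I$ with $\|D^i\psi\|\le1$ for $1\le i\le k$. The ball of radius $1/50$ about $G_t(y)$ lies in $\An$. So for $\psi\in\mathcal B$, Lemma \ref{lem:ift} and \eqref{eq:final} show that the equation
\[
y'=\tilde\eta(\psi(y',t),y,t)
\]
has a unique solution $y'=g^\psi(y,t)$ in this ball, and that $g^\psi=G_t+O(\eps)$. Define
\[
(\mathcal G\psi)(y,t):=\tilde\xi\bigl(\psi(g^\psi(y,t),t),y,t\bigr).
\]
By \eqref{eq:final}, the derivatives of $\mathcal G\psi$ of orders $1,\dots,k$ are at most $C\eps$. So $\mathcal G$ maps $\mathcal B$ into itself if $\eps$ is small. Moreover $|\partial_{x'}\tilde\xi|$ and $|\partial_{x'}\tilde\eta|$ are at most $C\eps$, so for $\psi,\psi'\in\mathcal B$,
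\[
\|g^\psi-g^{\psi'}\|_{C^0}+\|\mathcal G\psi-\mathcal G\psi'\|_{C^0}\le C\eps\|\psi-\psi'\|_{C^0}.
\]

Thus the iterates $\mathcal G^i\psi$, and the corresponding maps $g^{\mathcal G^i\psi}$, converge uniformly. They are bounded in $C^k$, so they converge in $C^{k-1}$. The limits satisfy \eqref{eq:invariance}. The limiting $\psi$ takes values in the interval $X_\ell\subset(0,1/8)$ of the first letter of $w_n$. The limiting $g$ is within $C\eps$ of $(G_t)$ in $C^{k-1}$, and $C\eps<\eps_0$ for small $\eps$.
\end{proof}

By \eqref{eq:invariance}, the graph $\{x=\psi_t(y)\}$ is mapped into itself by $T_{\sigma_nt}^p$, which acts on it as $g_t$.

\section{Almost every parameter}\label{sec:proofs}

In this section we prove Theorem \ref{thm:E}, and deduce Theorem \ref{thm:A} and its corollaries. We keep the notation of Section \ref{sec:renorm}.

\subsection{From circles to cycles}

\begin{lem}\label{lem:cycle}
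If $R[g_t]$ is $C^2$-conjugate to a rotation by a number in $\cD$, then $T_{\sigma_nt}$ has a quasi-periodic cycle of period $p=2n+2$.
\end{lem}

\begin{proof}
We drop $t$ from the notation, and write $T:=T_{\sigma_nt}$. Let
\[
\Gamma:=\{(\psi(y),y):v_g(y)=0\}.
\]
Condition (Q1) holds by hypothesis. The points of $\Gamma$ have periodic itinerary $w_n\lgg$ with respect to the disjoint intervals $X_\ell$. The letter $\lgg$ occurs once in each period, so the sets $T^j\Gamma$, $0\le j<p$, are disjoint.

It remains to check (Q2). The map $(x',y)\mapsto(\tilde\xi(x',y),y)$ is injective on $(0,1/8)\times\An$, because $x'$ is the first coordinate of the image of this point under $T^p$. It is therefore open on the interior of this set. By \eqref{eq:invariance}, its image contains a neighbourhood $W$ of $\Gamma$. For $(x,y)\in W$, the point $(x',y'):=T^p(x,y)$ thus satisfies
\[
x=\tilde\xi(x',y),\qquad y'=\tilde\eta(x',y).
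\]

Compare these equations with \eqref{eq:invariance}, and put $\Delta:=|x'-\psi(g(y))|$. By \eqref{eq:final},
\[
|x-\psi(y)|\le C\eps\Delta,\qquad|y'-g(y)|\le C\eps\Delta .
\]
Also $\Delta\le|x'-\psi(y')|+|y'-g(y)|$, so $\Delta\le2|x'-\psi(y')|$ for small $\eps$. Using \eqref{eq:normal}, we get
\[
|x-\psi(y)|\le\tfrac12|x'-\psi(y')|,\qquad|v_g(y')|\le\tfrac34|v_g(y)|+|x'-\psi(y')| .
\]

Now let $(x_j,y_j)$, $0\le j\le J$, be an orbit segment of $T^p$ in $W$. The first inequality gives $|x_j-\psi(y_j)|\le C2^{j-J}$. The second then gives $|v_g(y_j)|\le C((3/4)^j+2^{j-J})$. The distance from $(x_j,y_j)$ to $\Gamma$ is at most a constant times $|x_j-\psi(y_j)|+|v_g(y_j)|$, so (Q2) holds.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:E} and \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Fix $p_0\in\N$. Let $E$ be the set of $a\in P$ such that $T_a$ has a quasi-periodic cycle of period at least $p_0$. Let $E'$ be a Borel subset of $E$ of largest possible measure.

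Let $a_0\in P$ be arbitrary, and apply Section \ref{sec:renorm} at $a_0$. For large $n$, Propositions \ref{prop:annulus} and \ref{prop:model} and Lemma \ref{lem:cycle} give a Borel subset of $E\cap[a_0-\sigma_n,a_0+\sigma_n]$ of measure at least $c_0\sigma_n$. By maximality of $E'$,
\[
\Leb\bigl(E'\cap[a_0-\sigma_n,a_0+\sigma_n]\bigr)\ge c_0\sigma_n .
\]
Since $\sigma_n\to0$, the point $a_0$ is not a density point of $P\setminus E'$. So $P\setminus E'$ has no density points, and it is a null set by the Lebesgue density theorem. Taking the intersection over $p_0\in\N$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (i) was proved in Section \ref{sec:maps}. For (ii), Theorem \ref{thm:E} shows that almost every $T_a$ has quasi-periodic cycles of infinitely many periods. The measures they carry are non-periodic, and are distinct because their supports have different numbers of components. Each is stably maximizing in all $C^r(\T^3)$, $1<r\le\infty$, by Theorem \ref{thm:D}.
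\end{proof}

\subsection{Proofs of Corollaries \ref{cor:B} and \ref{cor:C}}

\begin{proof}[Proof of Corollary \ref{cor:B}]
(i) Fix $a_*>0$ with $a_*\|V\|_{C^k}<\delta/2$. Every family that is sufficiently $C^k$-close to $b\mapsto T_*+ba_*V$, $b\in[-1,1]$, lies in $\cU$. In terms of the parameter $a=ba_*$, it satisfies \eqref{eq:transverse}. Now apply Theorem \ref{thm:A}.

(ii) The set $P:=\{a:T+aV\in\cU\}$ is a bounded open interval, and the family $T_a:=T+aV$ satisfies $\partial_aT_a=V$. Again Theorem \ref{thm:A} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
We use the solenoid construction. Let $\mathbb B$ be the closed Euclidean unit ball of $\R^6$, and let $\iota:\T^3\to\frac12\mathbb B$ be a smooth embedding. With $a_*$ as above, consider the family
\[
(q,z)\mapsto\bigl(T_*(q)+ba_*V(q),\ \iota(q)+\lambda z\bigr),\qquad b\in[-1,1],
\]
on $N=\T^3\times\mathbb B$. Distinct preimages of a point under $T_*+ba_*V$ are uniformly separated. So for small $\lambda>0$ these maps embed $N$ into its interior.

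Take $\lambda$ so small that the vertical foliation satisfies the hypothesis of the $C^{k+1}$ section theorem \cite[Thm.~3.5]{HPS}. This is possible because the derivatives of the maps, and the inverses of the derivatives of $T_*+ba_*V$, are bounded independently of $\lambda$. Let $(\widehat T_b)$ be any family sufficiently $C^{k+2}$-close to the one above, and apply that theorem to $(b,q,z)\mapsto(b,\widehat T_b(q,z))$. It shows that the strong stable foliation of $\widehat T_b$ is $C^k$, jointly with $b$, and is $C^k$-close to the vertical foliation.

Sliding along the leaves to $\{z=0\}$ gives $C^k$ coordinates in which
\[
\widehat T_b(q,z)=\bigl(T_b(q),\Phi_b(q,z)\bigr),\qquad\|\partial_z\Phi_b\|\le1/2,
\]
where $(T_b)$ is a $C^k$ family as in the proof of Corollary \ref{cor:B}(i). The attractor of $\widehat T_b$ is a factor of the natural extension of the chaotic map $T_b$. It is therefore mixing, and has dense periodic points.

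By Theorem \ref{thm:E}, for almost every $b$ the map $T_b$ has a quasi-periodic cycle, generated by a circle $\Gamma$ of period $p$. Over $\Gamma$, the map $\widehat T_b^{\,p}$ contracts the fibres, and its base map is $C^2$-conjugate to a rotation. By the section theorem it has an invariant $C^2$ graph $\widehat\Gamma=\{(q,\zeta(q)):q\in\Gamma\}$, which satisfies (Q1).

Extend $\zeta$ to a Lipschitz map on $\T^3$. Along an orbit $(q_j,z_j)$ of $\widehat T_b^{\,p}$ near $\widehat\Gamma$ we have
\[
|z_{j+1}-\zeta(q_{j+1})|\le\tfrac12|z_j-\zeta(q_j)|+C\,d(q_j,\Gamma).
\]
So (Q2) for $\Gamma$ implies (Q2) for $\widehat\Gamma$. Thus $\widehat T_b$ has a quasi-periodic cycle, and Theorem \ref{thm:D} completes the proof.
\end{proof}

\begin{rem}
The exceptional parameters in Theorem \ref{thm:E} form a null set, but we do not claim that this set is meagre. Each individual circle can be mode locked on a dense open set of the parameters for which it is defined. We do not know whether a residual subset of $\cU$ has TPO in $C^\infty(\T^3)$.
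\end{rem}

\end{document}
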